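# A random field strictly lowers the critical temperature of the Ising model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every independent, identically distributed external field which is not identically zero strictly lowers the critical temperature of the Ising model on $\mathbb Z^d$. For a field of strength $\varepsilon$, the boundary influence decays exponentially whenever $\beta<\beta_c+c\varepsilon^2$. This settles the case $\beta=\beta_c$ of the weakly disordered model in dimensions $d\ge3$. We also prove a deterministic version, valid for fields with arbitrary signs. For $d\ge5$, we show that the resulting bound $\varepsilon^{-2}$ on the magnetic response at $\beta_c$ is sharp.

## 1 Introduction

### 1.1 Main results

Imry and Ma [IM75] predicted that a weak random field destroys the order of the Ising model in dimension two, but not in higher dimensions. In the plane this was proved by Aizenman and Wehr [AW90]. For Gaussian fields, the boundary influence is now known to decay exponentially at every temperature [DX21, AHP20].

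For $d\ge3$, order at low temperature was established in [Imb85, BK88] and given a short proof in [DZ24]. Let $\beta_c$ be the critical inverse temperature without a field. Ding, Liu and Xia [DLX24] showed that for every $\beta>\beta_c$, order survives a sufficiently weak Gaussian field. Ding, Song and Sun [DSS23] showed that for every $\beta<\beta_c$, the boundary influence decays exponentially in any field.

This leaves the point $\beta=\beta_c$. A random field is expected to be relevant there, so that the correlation length becomes finite and the transition moves to a lower temperature [FA79]. As far as we know, neither statement has been proved for weak disorder in any dimension $d\ge3$. We prove both.

Let $\Lambda\subset\mathbb Z^d$ be finite. Given couplings $J\ge0$ on the edges, a real field $g$ and a boundary condition $\tau\in\{-1,0,1\}^{\Lambda^c}$, let $\langle\cdot\rangle^\tau_{\Lambda,J,g}$ be the expectation under the measure on $\{-1,1\}^\Lambda$ proportional to
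$$
\exp\Big(\sum_{x\sim y}J_{xy}\sigma_x\sigma_y+\sum_{x\in\Lambda}g_x\sigma_x\Big),\qquad \sigma=\tau\text{ on }\Lambda^c .
$$
The first sum is over edges meeting $\Lambda$. We omit $\tau$ when $\tau\equiv0$, and write $\langle\cdot\rangle_\beta$ for the free infinite-volume state with $J\equiv\beta$ and $g\equiv0$. Set $\Lambda_L=[-L,L]^d\cap\mathbb Z^d$ and
$$
m_L(\beta,g)=\tfrac12\big(\langle\sigma_0\rangle^+_{\Lambda_L,\beta,g}-\langle\sigma_0\rangle^-_{\Lambda_L,\beta,g}\big),\qquad \psi(s)=\min\{s^2,1\}.
$$

**Theorem 1.1.** Let $d\ge2$. There exist $c_*\in(0,\beta_c/8)$ and $C<\infty$, depending only on $d$, with the following property. Let $(g_x)$ be independent random variables with $\mathbb E\,\psi(g_x)\ge\rho>0$ for all $x$. Let $\beta\in[\beta_c/2,2\beta_c]$ and $\beta'=\beta-c_*\rho$. Then, for all $L\ge5$ and $x,y\in\Lambda_L$,
$$
\mathbb E\,m_L(\beta,g)\le C\,\langle\sigma_0\rangle^+_{\Lambda_{L-1},\beta',0},\tag{1.1}
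$$
$$
\mathbb E\max_\tau\,\langle\sigma_x;\sigma_y\rangle^\tau_{\Lambda_L,\beta,g}\le C\,\langle\sigma_x\sigma_y\rangle_{\beta'}.\tag{1.2}
$$
In particular, if $\beta<\beta_c+c_*\rho$, these quantities decay exponentially in $L$ and in $|x-y|$ respectively, and the Gibbs state is almost surely unique.

Here $\langle\cdot\,;\cdot\rangle$ denotes the covariance. No symmetry, density or moment assumption is made on the field. For $g=\varepsilon\xi$ with $\xi$ i.i.d. standard Gaussian and $\varepsilon\le1$, one can take $\rho$ of order $\varepsilon^2$. Together with [DSS23, DLX24], this gives the following picture for Gaussian fields in $d\ge3$: the boundary influence decays exponentially for every $\varepsilon>0$ if and only if $\beta\le\beta_c$.

The mechanism behind Theorem 1.1 works for each realization of the field.

**Theorem 1.2.** Let $d\ge2$. The constants above can be chosen so that, for all $\beta\in[\beta_c/2,2\beta_c]$, all $g:\mathbb Z^d\to\mathbb R$ and all $L\ge5$,
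$$
m_L(\beta,g)\le C\,\langle\sigma_0\rangle^+_{\Lambda_{L-4},J^g,0},\qquad\text{where}\quad J^g_{xy}=\beta-c_*\big(\psi(g_x)+\psi(g_y)\big).
$$

For a field with values $\pm\varepsilon$, we thus obtain exponential decay for $\beta<\beta_c+2c_*\psi(\varepsilon)$, uniformly over all choices of signs. Alternating signs correspond to the Ising antiferromagnet in a uniform field $H$. Its Gibbs state is therefore unique for $\beta<\beta_c+2c_*\psi(H)$, so a small field lowers the Néel temperature at least quadratically.

Our last result shows that the exponent $2$ is the correct one above four dimensions. Let $M(\varepsilon,H)$ be the averaged magnetization at $\beta_c$ in the field $\varepsilon\xi+H$. For $d\ge5$ it is known that $M(0,H)\asymp H^{1/3}$.

**Theorem 1.3.** Let $d\ge5$. There exists $C<\infty$ such that for all $\varepsilon,H\in(0,1]$,
$$
M(0,H)-C\varepsilon\le M(\varepsilon,H)\le\min\{M(0,H),\,CH/\varepsilon^2\}.
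$$
Consequently, $M(\varepsilon,H)/M(0,H)$ tends to $1$ if $\varepsilon H^{-1/3}\to0$, and to $0$ if $\varepsilon H^{-1/3}\to\infty$. Moreover, $\sup_{H>0}M(\varepsilon,H)/H\asymp\varepsilon^{-2}$ as $\varepsilon\to0$.

We do not prove a matching upper bound on the shift of the critical point itself. The predicted shift is $\varepsilon^{2/\gamma}$, where $\gamma$ is the susceptibility exponent of the pure model [FA79]. This agrees with Theorem 1.1 for $d\ge5$, but should be larger than $\varepsilon^2$ for $d=3$.

### 1.2 Comparison with earlier results

The closest earlier result is the inequality of [DSS23], recalled in (2.1), which gives $m_L(\beta,g)\le m_L(\beta,0)$. Since the pure transition is continuous [ADS15], it implies uniqueness at $\beta_c$. It cannot give exponential decay there, because $m_L(\beta_c,0)$ does not decay exponentially, and it gives no decay for $\beta>\beta_c$. Theorem 1.2 is a strict form of this inequality. For $d\ge3$ and $\beta\ge\beta_c$, exponential decay in a centered random field was known for strong disorder; see [FI84, CJN18].

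Strict inequalities between critical points are usually proved by comparing partial derivatives [AG91, BGK93]. That method needs monotonicity in the perturbation, which is not available for fields of both signs. Such fields can even cancel exactly on other graphs. Attach a pendant vertex with field $s$ to each site of $\mathbb Z^d$, and put the field $-\operatorname{artanh}(\tanh\beta\tanh s)$ on the site itself. The spins on $\mathbb Z^d$ then follow the zero-field law. A proof of Theorem 1.2 must therefore use the geometry of the lattice.

In the plane, Ding, Huang and Xia [DHX23] identified $L^{-7/8}$ as the disorder strength at which a critical box of size $L$ starts to feel the field. Theorem 1.3 is an analogue for $d\ge5$, with the uniform field in place of the box.

### 1.3 Outline of the proofs

Our argument resembles one of Huang, Papon and Xia [HPX26]. To show that a near-critical random field makes the planar spin loops singular, they account for the field one box at a time. Each relevant box contributes a small second-order term of a definite sign. The estimate is uniform in what happens outside the box, so the contributions accumulate.

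A similar accumulation occurs for the boundary influence. The one-box estimate of [HPX26] rests on planar crossing arguments, whereas we use a different one. We view the induction of [DSS23] as an exploration of the sites where the plus and minus measures disagree. At each step, the disagreement spreads with at most its zero-field probability. We compute the loss, which is quadratic in a quantity that we call the bias of the step.

A single bias may vanish, because neighboring fields can compensate each other. However, when the exploration first reaches a small box centered at $z$, some nearby step has bias at least of order $\min\{|g_z|,1\}$. This step is reached with probability bounded below, and its effect on the target spin is comparable to that of the whole box. The resulting loss pays for lowering one coupling in the box by an amount of order $\psi(g_z)$.

**Organization of the paper.** Section 2 collects the background. Section 3 derives Theorems 1.1 and 1.2 from a comparison inequality, which is proved in Section 4. Theorem 1.3 is proved in Section 5.

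## 2 Background

### 2.1 Notation

Throughout, $d\ge2$ and $\beta\in[\beta_c/2,2\beta_c]$. The constants $c,C,c_1,c_2,\dots$ are positive and depend only on $d$. Distances are measured in the $\ell^\infty$ norm, and $\mathbf e_1,\dots,\mathbf e_d$ is the standard basis. For an edge $e=\{x,y\}$ we write $\sigma_e=\sigma_x\sigma_y$.

For $z\in\mathbb Z^d$, let $Q_z=z+\Lambda_2$. Let $\partial Q_z$ be the set of vertices outside $Q_z$ that have a neighbor in $Q_z$; it consists of $2d$ faces. We call $B_z=Q_z\cup\partial Q_z$ the *block* of $z$, and $e_z=\{z,z+\mathbf e_1\}$ its *central edge*. Points at distance at least $7$ have disjoint blocks. For a set $Z$, we put $Q_Z=\bigcup_{z\in Z}Q_z$.

### 2.2 Basic properties of the model

We freely use the FKG, Griffiths and GHS inequalities, the domain Markov property and the Edwards–Sokal coupling; see [FV17, Gri06]. We also use the following results.

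1. **Sharpness** [ABF87, DT16]. For $\beta<\beta_c$, both $\langle\sigma_0\rangle^+_{\Lambda_L,\beta,0}$ and $\langle\sigma_0\sigma_x\rangle_\beta$ decay exponentially.

2. **The Ding–Song–Sun inequality** [DSS23]. For every real field $g$ and every field $h\ge0$,
$$
\tfrac12\big(\langle\sigma_x\rangle_{\Lambda,J,g+h}-\langle\sigma_x\rangle_{\Lambda,J,g-h}\big)\le\langle\sigma_x\rangle_{\Lambda,J,h}.\tag{2.1}
$$
Differentiating at $h=0$ gives $0\le\langle\sigma_x;\sigma_y\rangle_{\Lambda,J,g}\le\langle\sigma_x\sigma_y\rangle_{\Lambda,J,0}$.

3. **Mean-field bounds** [FSS76, Aiz82, AF86, ABF87]. For $d\ge5$, $\beta<\beta_c$ and $H\in(0,1]$,
$$
\sum_x\langle\sigma_0\sigma_x\rangle_{\beta_c}^2\le C,\qquad \sum_x\langle\sigma_0\sigma_x\rangle_\beta\le\frac C{\beta_c-\beta},\qquad cH^{1/3}\le M(0,H)\le CH^{1/3}.\tag{2.2}
$$

Items 2 and 3 are used only in Section 5.

## 3 Shift of the critical point

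Fix a finite set $\Lambda$, a nonempty set $D\subset\Lambda$ and a vertex $o\in\Lambda\setminus D$. Define
$$
\Phi(J)=\langle\sigma_o\mid\sigma\equiv+1\text{ on }D\rangle_{\Lambda,J,0}.
$$
This is the probability that $o$ is connected to $D$ in the FK–Ising model with $D$ wired. It has the following two properties.

- **(a)** It is increasing and concave in each $J_e$ separately. Indeed, under the conditioned measure, Griffiths' inequalities give $\partial_{J_e}\Phi=\langle\sigma_o;\sigma_e\rangle\ge0$ and $\partial^2_{J_e}\Phi=-2\langle\sigma_e\rangle\langle\sigma_o;\sigma_e\rangle\le0$.
- **(b)** Changing $k$ couplings within $[\beta/2,\beta]$ changes $\Phi$ by a factor of at most $C^k$, since the same holds for the FK probability of each configuration.

The main input is the following comparison inequality.

**Proposition 3.1 (comparison).** There exists $\delta=\delta(d)\in(0,\beta_c/4]$ such that the following holds. Let $Z$ be a set of points whose blocks are disjoint subsets of $\Lambda\setminus D$, and assume that $o\notin Q_Z$. Then, for every $g\in\mathbb R^\Lambda$,
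$$
\tfrac12\Big(\langle\sigma_o\mid\sigma\equiv+1\text{ on }D\rangle_{\Lambda,\beta,g}-\langle\sigma_o\mid\sigma\equiv-1\text{ on }D\rangle_{\Lambda,\beta,g}\Big)\le\Phi(J^Z),
$$
where $J^Z=\beta-\delta\sum_{z\in Z}\psi(g_z)\mathbf 1_{e_z}$.

The second input spreads a reduction of the central edges over all nearby edges.

**Lemma 3.2 (spreading).** There exists $c_1\in(0,1]$ such that the following holds. Let $t_z\in[0,\beta/2]$ for $z\in Z$, and let $E$ be a set of edges. Suppose that each $e\in E$ is assigned a point $z(e)\in Z$ such that $e$ and $e_{z(e)}$ lie in a common rectangular box, with side lengths in $[1,20]$, contained in $\Lambda\setminus(D\cup\{o\})$. Then
$$
\Phi\Big(\beta-\sum_{z\in Z}t_z\mathbf 1_{e_z}\Big)\le\Phi\Big(\beta-c_1\sum_{e\in E}t_{z(e)}\mathbf 1_e\Big).
$$

We first deduce the two theorems, with $c_*=c_1\delta/4$.

*Proof of Theorem 1.1.* For (1.1), take $\Lambda=\Lambda_{L+1}$, $D=\Lambda_{L+1}\setminus\Lambda_L$, $o=0$ and $Z=(7\mathbb Z^d\cap\Lambda_{L-3})\setminus\{0\}$. Proposition 3.1 gives $m_L(\beta,g)\le\Phi(J^Z)$. The couplings $J^Z_{e_z}$ are independent. Applying Jensen's inequality to one of them at a time, we get from (a) that
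$$
\mathbb E\,\Phi(J^Z)\le\Phi\Big(\beta-\delta\rho\sum_{z\in Z}\mathbf 1_{e_z}\Big).
$$

Every $v\in\Lambda_L$ is within distance $9$ of $7\mathbb Z^d\cap\Lambda_{L-3}$. Using the boxes $(v+\Lambda_{10})\cap\Lambda_L$, we may therefore apply Lemma 3.2 to all edges of $\Lambda_L$ at distance more than $20$ from $0$. By (b), the other edges of $\Lambda_L$ can be lowered too, at the cost of a constant factor. All couplings inside $\Lambda_L$ are now at most $\beta'$. Conditioning the spins outside $\Lambda_{L-1}$ to be $+1$ only increases $\Phi$, and (1.1) follows.

For (1.2), we may assume $x\ne y$. Take $\Lambda=\Lambda_L$, $D=\{y\}$ and $o=x$. Let $Z$ consist of the points of $7\mathbb Z^d\cap\Lambda_{L-3}$ whose blocks avoid $x$ and $y$. The boundary condition $\tau$ acts as an extra field on $\Lambda_L\setminus\Lambda_{L-1}$, so it does not affect $J^Z$. Since
$$
\langle\sigma_x;\sigma_y\rangle=(1-\langle\sigma_y\rangle^2)\cdot\tfrac12\big(\langle\sigma_x\mid\sigma_y=1\rangle-\langle\sigma_x\mid\sigma_y=-1\rangle\big),
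$$
the maximum in (1.2) is at most $\Phi(J^Z)$. We repeat the steps above, now using (b) for the edges within distance $20$ of $\{x,y\}$. This gives
$$
\mathbb E\,\Phi(J^Z)\le C\langle\sigma_x\sigma_y\rangle_{\Lambda_L,\beta',0}\le C\langle\sigma_x\sigma_y\rangle_{\beta'}.
$$

If $\beta'<\beta_c$, exponential decay follows from sharpness. Applying (1.1) around each vertex shows that the plus and minus states almost surely have the same magnetizations. By FKG, the Gibbs state is then unique. ∎

*Proof of Theorem 1.2.* Take $\Lambda$, $D$ and $o$ as for (1.1). Go through the points of $\Lambda_{L-3}\setminus\Lambda_2$ in order of decreasing $\psi(g_\cdot)$. Put a point in $Z$ if it is at distance at least $7$ from all points already chosen. Then every $v\in\Lambda_{L-3}\setminus\Lambda_2$ is within distance $6$ of some $z\in Z$ with $\psi(g_z)\ge\psi(g_v)$.

Let $E$ consist of the edges of $\Lambda_{L-3}$ at distance more than $20$ from $0$. For $e=\{x,y\}\in E$, let $z(e)$ be such a point for the endpoint with the larger value of $\psi$. Then $\psi(g_{z(e)})\ge\frac12(\psi(g_x)+\psi(g_y))$. Apply Proposition 3.1, Lemma 3.2 and (b), and then condition the spins outside $\Lambda_{L-4}$ to be $+1$. ∎

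*Proof of Lemma 3.2.* We use the heat-bath argument of [BGK93]. Let $J$ take values in $[\beta/2,\beta]$ and set $p_e=1-e^{-2J_e}$. Let $\phi^0\le\phi^1$ be the FK–Ising measures with $D$ wired and with $D\cup\{o\}$ wired. By the Edwards–Sokal coupling,
$$
\partial_{J_e}\Phi=\frac{2(1+\Phi)}{p_e}\,\pi_e,\qquad\text{where}\quad\pi_e=\phi^1(e\text{ open})-\phi^0(e\text{ open}).
$$

Let $e,e'$ be two sides of a unit square whose vertices lie in $\Lambda\setminus(D\cup\{o\})$. We claim that $\pi_e\ge c\pi_{e'}$. Take a monotone coupling $\omega^0\le\omega^1$ of the two measures. The configurations differ at $e'$ with probability $\pi_{e'}$.

Now resample each edge touching the square, except $e$ and $e'$, by a heat-bath update that uses the same uniform variable in both copies. This preserves the marginals and the order. With conditional probability at least $c$, in both copies the other two sides of the square become open and all remaining resampled edges become closed.

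If this happens and the copies differ at $e'$, then the endpoints of $e$ are connected off $e$ in $\omega^1$ but not in $\omega^0$. Resampling $e$ then makes the copies differ at $e$ with probability $p_e-p_e/(2-p_e)\ge c$. This proves the claim.

For $e\in E$, the edges $e$ and $e_{z(e)}$ are linked by a bounded chain of such squares. Hence $\partial_{J_e}\Phi\le C\,\partial_{J_{e_{z(e)}}}\Phi$. Along the line segment from the first coupling in the statement to the second, the derivative of $\Phi$ is
$$
\sum_{z\in Z}t_z\Big(\partial_{J_{e_z}}\Phi-c_1\sum_{e:\,z(e)=z}\partial_{J_e}\Phi\Big).
$$
Each inner sum has a bounded number of terms, so the derivative is nonnegative for small $c_1$. ∎

## 4 Exploring the disagreements: proof of Proposition 3.1

### 4.1 One step of the exploration

**Definition 4.1.** A *state* is a triple $\mathsf s=(D,h,g)$, where $D\subset\Lambda$ and $h,g$ are real functions on $\Lambda\setminus D$. We require that $h_v\in\{0,\beta,\dots,n_v\beta\}$, where $n_v$ is the number of neighbors of $v$ in $D$. A vertex $v$ is *active* if $h_v>0$.

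Under the measure $\mu^\pm_{\mathsf s}$, the spins on $D$ equal $\pm1$. The other spins follow the Ising measure on $\Lambda\setminus D$ with free boundary condition, coupling $\beta$ and field $g\pm h$. We set
$$
u_o(\mathsf s)=\tfrac12\big(\mu^+_{\mathsf s}[\sigma_o]-\mu^-_{\mathsf s}[\sigma_o]\big).
$$

The left-hand side in Proposition 3.1 is $u_o(\mathsf s)$ for the state with $h_v=n_v\beta$.

Let $v$ be active. Summing over the other spins gives $\mu^\pm_{\mathsf s}[\sigma_v]=\tanh(g_v\pm h_v+\ell^\pm)$, where $\ell^\pm$ do not depend on $g_v$ or $h_v$. We have $|\ell^\pm|\le(2d-n_v)\beta$, and $\ell^+\ge\ell^-$ by FKG. Set
$$
\theta=g_v+\tfrac12(\ell^++\ell^-),\qquad b=\tfrac12(\ell^+-\ell^-),\qquad a=b+h_v .
$$
Then $\mu^\pm_{\mathsf s}[\sigma_v]=\tanh(\theta\pm a)$ and $0\le b\le a\le2d\beta$. We call $\theta$ the *bias* of $v$ in $\mathsf s$.

*Exploring* $v$ produces two new states.

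- In $\mathsf s^1$, the vertex $v$ is added to $D$, and $h$ is increased by $\beta$ at its neighbors outside $D$. Thus $\mu^\pm_{\mathsf s^1}=\mu^\pm_{\mathsf s}[\,\cdot\mid\sigma_v=\pm1]$.
- In $\mathsf s^0$, we replace $h_v$ by $0$ and $g_v$ by the value $g'_v$ given by the next lemma.

Writing both measures as mixtures with common weights is the idea of the induction in [DSS23]. What we need in addition is the dependence of the weight on $\theta$.

**Lemma 4.2.** There exist $g'_v\in\mathbb R$ and $p\in(0,1)$ such that, for both signs,
$$
\mu^\pm_{\mathsf s}=p\,\mu^\pm_{\mathsf s^1}+(1-p)\,\mu^\pm_{\mathsf s^0}.\tag{4.1}
$$
With $\lambda(b)=\int_b^{b+h_v}(1+\tanh t)\,dt$, we have
$$
-\log(1-p)\le\big(1-e^{-8d\beta}\tanh^2\theta\big)\,\lambda(b).\tag{4.2}
$$
Moreover, $c\le p\le1-c$ if $|\theta|\le1$.

*Proof.* For a given sign, the three measures have the same conditional law given $\sigma_v$. It is therefore enough to match the means of $\sigma_v$.

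Any pair $-1<m^-\le m^+<1$ can be written uniquely as
$$
m^\pm=\pm1+\frac{2(r\mp1)}{1+S},\qquad |r|<1,\quad S\ge1.\tag{4.3}
$$
In these coordinates,
$$
\frac{(1+m^+)(1-m^-)}{(1-m^+)(1+m^-)}=\frac{S^2-r^2}{1-r^2}.
$$
Hence $\operatorname{artanh}m^+-\operatorname{artanh}m^-=2t$ if and only if $S=S(t)$, where
$$
S(t)=\sqrt{r^2+(1-r^2)e^{4t}}.
$$

The pair $\tanh(\theta\pm a)$ has coordinates $(r,S(a))$, with
$$
r=\frac{\sinh2\theta}{\cosh2\theta+e^{-2a}},\qquad\text{so that}\qquad \tanh|\theta|\le|r|\le\tanh2|\theta| .
$$
The pair with coordinates $(r,S(b))$ has the form $\tanh(\theta'\pm b)$. It is the pair of means of $\sigma_v$ in $\mathsf s^0$ if we take $g'_v=g_v+\theta'-\theta$. By (4.3), the identity (4.1) then holds with $1-p=(1+S(b))/(1+S(a))$.

Since $S'=2(S^2-r^2)/S$, we obtain
$$
-\log(1-p)=\int_b^a\frac{2S(t)}{1+S(t)}\Big(1-\frac{r^2}{S(t)^2}\Big)\,dt .
$$
We have $1\le S(t)\le e^{2t}$. The integrand therefore lies between $1-r^2$ and $(1+\tanh t)(1-r^2e^{-4t})$. Both conclusions follow, as $h_v\ge\beta$ and $a\le2d\beta$. ∎

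We now compare this step with the zero-field model. Let $Z$ be a set of points with disjoint blocks in $\Lambda$, such that $D\cap Q_Z=\emptyset$. Under the *reference measure* $\nu^Z_{\mathsf s}$, the spins on $D$ equal $+1$. The others follow the free Ising measure on $\Lambda\setminus D$ with couplings $J^Z$ and field $h$. Define
$$
\Delta^Z_o(\mathsf s)=\nu^Z_{\mathsf s}[\sigma_o]-u_o(\mathsf s).
$$

Let $v\notin Q_Z$ be active. Exploring $v$ does not change $J^Z$, and all couplings at $v$ equal $\beta$. Define $b_0\ge0$ by $\tanh b_0=\nu^Z_{\mathsf s^0}[\sigma_v]$. Matching the means of $\sigma_v$ gives
$$
\nu^Z_{\mathsf s}=q\,\nu^Z_{\mathsf s^1}+(1-q)\,\nu^Z_{\mathsf s^0},\qquad 1-q=\frac{1-\tanh(b_0+h_v)}{1-\tanh b_0}=e^{-\lambda(b_0)} .
$$
Combining this with (4.1), we get the basic recursion
$$
\Delta^Z_o(\mathsf s)=p\,\Delta^Z_o(\mathsf s^1)+(1-p)\,\Delta^Z_o(\mathsf s^0)+(q-p)\big(\nu^Z_{\mathsf s^1}[\sigma_o]-\nu^Z_{\mathsf s^0}[\sigma_o]\big).\tag{4.4}
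$$
The last bracket is nonnegative by FKG.

To control $q-p$, let $\mathsf s^*$ be obtained from $\mathsf s$ by replacing $h_v$ by $0$ and $g_v$ by $g_v-\theta$. Then $\Delta^Z_v(\mathsf s^*)=\tanh b_0-\tanh b$. The function $\lambda$ is increasing, and $\lambda(b_0)\in[\beta,4d\beta]$. So (4.2) shows that
$$
\Delta^Z_v(\mathsf s^*)\ge0\quad\Longrightarrow\quad q-p\ge c_2\tanh^2\theta .\tag{4.5}
$$

### 4.2 The induction

**Definition 4.3.** A pair $(\mathsf s,Z)$ is *admissible* if the blocks of $Z$ are disjoint subsets of $\Lambda$ and one of the following holds.

- **(i)** The set $D$ meets none of these blocks.
- **(ii)** The set $D$ contains exactly one vertex $x$ of their union, $x\in\partial Q_z$ for some $z\in Z$, and the neighbor of $x$ in $Q_z$ is active.

Let $\mathrm P(Z)$ be the following assertion: $\Delta^Z_o(\mathsf s)\ge0$ for every state $\mathsf s$ such that $(\mathsf s,Z)$ is admissible, and every $o\in\Lambda\setminus Q_Z$.

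**Lemma 4.4 (one block).** There exists $\delta=\delta(d)\in(0,\beta_c/4]$ such that the following holds. Let $(\mathsf s,Z)$ be of type (ii), and assume $\mathrm P(Z\setminus\{z\})$. Then $\Delta^Z_o(\mathsf s)\ge0$ for all $o\in\Lambda\setminus Q_Z$.

We prove this lemma in Section 4.3.

*Proof of Proposition 3.1.* It suffices to prove $\mathrm P(Z)$ for every $Z$, which we do by induction on $|Z|$. By Lemma 4.4, the assertion holds for pairs of type (ii). There are no such pairs when $Z=\emptyset$.

For pairs of type (i), we use a second induction, in lexicographic order on $|\Lambda\setminus D|$ and the number of active vertices. If there is no active vertex, then $u_o(\mathsf s)$ and $\nu^Z_{\mathsf s}[\sigma_o]$ both equal $\mathbf 1_{\{o\in D\}}$.

Otherwise, explore an active vertex $v$. It has a neighbor in $D$, so $v\notin Q_Z$. The states $\mathsf s^0$ and $\mathsf s^*$ are of type (i) and have fewer active vertices. The state $\mathsf s^1$ has a larger set $D$. It is of type (ii) if $v$ lies in a block, and of type (i) otherwise.

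The assertion thus holds for all three states. By (4.5), we have $q\ge p$. Every term on the right-hand side of (4.4) is then nonnegative. ∎

### 4.3 The loss in one block: proof of Lemma 4.4

Write $Z'=Z\setminus\{z\}$ and $Y=\partial Q_z\setminus\{x\}$. Choose coordinates in which $z=0$ and the first coordinate of $x$ is $3$. Let $x,y_1,\dots,y_n=z$ be a shortest lattice path whose first three steps are in the direction $-\mathbf e_1$. Let $w_1,\dots,w_{2d-1}$ be the neighbors of $z$ that are not on this path.

We form a finite tree of steps, starting from $\mathsf s$. First explore $y_1,\dots,y_n$ in turn, following only the outcome $1$. Then explore $w_1,\dots,w_{2d-1}$ in turn, following both outcomes each time. Each vertex is active when its turn comes. A *node* is a pair $(\mathsf t,v)$, consisting of a state in this tree and the vertex explored in it. Every branch has at most $4d$ nodes.

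The field $g_z$ is unchanged up to the exploration of $z$. Our first claim is that it must show up in one of the biases.

**Claim 4.5.** There exists $c_3\in(0,1]$ such that some node has bias $|\theta|\ge c_3|g_z|$.

Let $\varphi(\sigma_Y)$ be the conditional expectation of $\sigma_o$ given $\sigma_Y$ under $\nu^{Z'}_{\mathsf s}$. Since $o\notin Q_z$, the Markov property shows that conditioning also on the spins in $Q_z$ has no further effect. For the same reason, $\varphi$ does not change along the tree and does not depend on the coupling of $e_z$. By FKG, $\varphi$ is increasing. Let $I=\varphi(+)-\varphi(-)$ be its oscillation.

**Claim 4.6.** Every node $(\mathsf t,v)$ satisfies $\nu^{Z'}_{\mathsf t^1}[\sigma_o]-\nu^{Z'}_{\mathsf t^0}[\sigma_o]\ge cI$.

The constants in both claims, like those in Section 4.1, do not depend on $\delta\in(0,\beta_c/4]$.

*Proof of Lemma 4.4.* At each node $(\mathsf t,v)$, the states $\mathsf t,\mathsf t^0,\mathsf t^1,\mathsf t^*$ are of type (i) with respect to $Z'$, and $o,v\notin Q_{Z'}$. By $\mathrm P(Z')$, the conclusion of (4.5) holds at each node. Also, all terms of the recursion (4.4) for $Z'$ are nonnegative.

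Let $\kappa=c_3\min\{|g_z|,1\}$. By Claim 4.5, some branch contains a node with $|\theta|\ge\kappa$. Consider the first such node on that branch. The nodes before it have $|\theta|\le1$, so their weights $p$ and $1-p$ are at least $c$ by Lemma 4.2. Iterating (4.4) down to this node and using Claim 4.6, we obtain
$$
\Delta^{Z'}_o(\mathsf s)\ge c\,I\tanh^2\kappa\ge c_4\,\psi(g_z)\,I .
$$

On the other hand, the derivative of the reference magnetization at $o$ with respect to the coupling of $e_z$ is the covariance of $\varphi$ and $\sigma_{e_z}$. This is at most $I$. Hence
$$
\nu^{Z'}_{\mathsf s}[\sigma_o]-\nu^Z_{\mathsf s}[\sigma_o]\le\delta\,\psi(g_z)\,I .
$$
Taking $\delta=\min\{c_4,\beta_c/4\}$ gives $\Delta^Z_o(\mathsf s)\ge0$. ∎

*Proof of Claim 4.5.* Let $\Theta$ be the largest value of $|\theta|$ over all nodes. For a state $\mathsf t$ and a set $A$ of vertices, define the failure of spin-flip symmetry on $A$ by
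$$
\alpha_A(\mathsf t)=\max_{\eta\in\{-1,1\}^A}\big|\mu^+_{\mathsf t}[\sigma_A=\eta]-\mu^-_{\mathsf t}[\sigma_A=-\eta]\big|.
$$
Here $\sigma_A$ is the restriction of $\sigma$ to $A$, and $\alpha_\emptyset=0$.

Let $(\mathsf t,v)$ be a node and $v\notin A$. By the definition of $\mathsf t^1$ and by (4.1),
$$
\begin{aligned}
\mu^\pm_{\mathsf t}[\sigma_v=\pm1,\ \sigma_A=\pm\eta]&=\tfrac12\big(1+\tanh(a\pm\theta)\big)\,\mu^\pm_{\mathsf t^1}[\sigma_A=\pm\eta],\\
\mu^\pm_{\mathsf t}[\sigma_A=\pm\eta]&=p\,\mu^\pm_{\mathsf t^1}[\sigma_A=\pm\eta]+(1-p)\,\mu^\pm_{\mathsf t^0}[\sigma_A=\pm\eta].
\end{aligned}
$$
The probabilities with $\sigma_v=\mp1$ are the differences of these two lines. Comparing the two signs gives
$$
\alpha_{A\cup\{v\}}(\mathsf t)\le\Theta+2\max\{\alpha_A(\mathsf t^0),\alpha_A(\mathsf t^1)\}.
$$

Now let $(\mathsf t,z)$ be the node at which $z$ is explored, and let $W=\{w_1,\dots,w_{2d-1}\}$. Iterating the last bound over the subtree rooted at $\mathsf t^1$ yields $\alpha_W(\mathsf t^1)\le4^d\,\Theta$.

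The neighbors of $z$ outside the set $D$ of $\mathsf t$ are exactly the vertices of $W$. Let $\Sigma=\sum_{w\in W}\sigma_w$. Flipping the spin at $z$ shows that
$$
e^{-2(a\pm\theta)}=\frac{\mu^\pm_{\mathsf t}[\sigma_z=\mp1]}{\mu^\pm_{\mathsf t}[\sigma_z=\pm1]}=e^{-2(h_z\pm g_z)}\,\mu^\pm_{\mathsf t^1}\big[e^{\mp2\beta\Sigma}\big].
$$
Dividing one of these identities by the other, we find
$$
4|g_z-\theta|=\Big|\log\mu^+_{\mathsf t^1}\big[e^{-2\beta\Sigma}\big]-\log\mu^-_{\mathsf t^1}\big[e^{2\beta\Sigma}\big]\Big|\le C\,\alpha_W(\mathsf t^1),
$$
because $|\Sigma|\le2d$. Therefore $|g_z|\le C\Theta$. ∎

*Proof of Claim 4.6.* Let $D$ now denote the first component of $\mathsf t$. We first show that $v$ is connected to every vertex of $Y$ in $B_z\setminus D$. This is where the geometry of $\mathbb Z^d$ is used.

Let $P=\{x,y_1,\dots,y_n\}\cup W$, so that $D\cap B_z\subset P$. The set $Y$ lies in a single component of $B_z\setminus P$, for the following two reasons.

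- The slice of $B_z$ with first coordinate $-2$ is connected and avoids $P$. Every face of $\partial Q_z$ not containing $x$ is connected, avoids $P$, and meets or neighbors this slice.
- A vertex $x'\ne x$ of the remaining face has the neighbor $x'-\mathbf e_1\notin P$. The slice with first coordinate $2$ meets $P$ only in $y_1$. So one of the two rays from $x'-\mathbf e_1$ in the directions $\pm\mathbf e_2$ reaches another face without meeting $P$.

It remains to join $v$ to $Y$. Suppose first that $v=w_j$. Then neither $2w_j$ nor $3w_j$ is in $P$, since a shortest path to $0$ through either of them would contain $w_j$. Thus $w_j,2w_j,3w_j$ is a path to $Y$ outside $D$. If instead $v=y_i$, then $y_i,\dots,y_n$ and $w_1$ are still outside $D$, and we reach $Y$ through them.

Let $K$ be the component of $v$ in $B_z\setminus D$, so that $Y\subset K$. Order $K$, starting from $v$, so that every later vertex has an earlier neighbor. Write $\nu=\nu^{Z'}_{\mathsf t^0}$, and take a monotone coupling of $\nu[\,\cdot\mid\sigma_v=1]$ and $\nu[\,\cdot\mid\sigma_v=-1]$. Resample the spins of $K\setminus\{v\}$ in this order, by heat-bath updates with shared uniform variables. This preserves the marginals and the order.

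All local fields under $\nu$ lie in $[-2d\beta,2d\beta]$, and all couplings inside $B_z$ equal $\beta$. So whenever the two copies differ at an earlier neighbor, an update makes them differ at the current vertex with probability at least $c$. With probability at least $c^{|B_z|}$, they finally differ on all of $K$. Since $\varphi$ is increasing, we conclude that
$$
\nu^{Z'}_{\mathsf t^1}[\sigma_o]-\nu^{Z'}_{\mathsf t^0}[\sigma_o]=\nu[\sigma_v=-1]\,\big(\nu[\varphi\mid\sigma_v=1]-\nu[\varphi\mid\sigma_v=-1]\big)\ge cI .
$$
∎

## 5 The crossover above four dimensions

*Proof of Theorem 1.3.* We work at $\beta_c$ in $\Lambda_L$, with free boundary condition and field $\sqrt t\,\xi+H$. Write $\langle\cdot\rangle_{t,H}$ for the Gibbs expectation. Let $f_L(t,H)$ be the expected logarithm of the partition function, divided by $|\Lambda_L|$. For $H>0$, Theorem 1.1 shows that the influence of the boundary vanishes. So both $\mathbb E\langle\sigma_0\rangle_{t,H}$ and $\partial_Hf_L(t,H)$ converge to $M(\sqrt t,H)$ as $L\to\infty$.

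*Upper bound.* By the symmetry of $\xi$, by FKG and by (2.1),
$$
0\le\mathbb E\langle\sigma_x\rangle_{t,H}=\tfrac12\,\mathbb E\big[\langle\sigma_x\rangle_{t,H}-\langle\sigma_x\rangle_{t,-H}\big]\le M(0,H).\tag{5.1}
$$
In particular $M(\varepsilon,H)\le M(0,H)$.

Next, $\mathbb E\,\psi(\varepsilon\xi_0+H')\ge c\varepsilon^2$ for every $H'\in\mathbb R$. Hence (1.2) and (2.2) give
$$
\partial_{H'}\mathbb E\langle\sigma_0\rangle_{\varepsilon^2,H'}=\sum_{y\in\Lambda_L}\mathbb E\langle\sigma_0;\sigma_y\rangle_{\varepsilon^2,H'}\le C\varepsilon^{-2}.
$$
The averaged magnetization vanishes at $H'=0$, so $M(\varepsilon,H)\le CH/\varepsilon^2$.

*Lower bound.* If $\varepsilon\ge H^{1/3}$, the bound follows from $M(0,H)\le C\varepsilon$. Assume then that $\varepsilon<H^{1/3}$. Gaussian integration by parts gives
$$
\partial_tf_L=\tfrac12(1-R_L),\qquad R_L(t,H)=\frac1{|\Lambda_L|}\sum_{x\in\Lambda_L}\mathbb E\big[\langle\sigma_x\rangle_{t,H}^2\big].
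$$
By the Gaussian Poincaré inequality, the covariance form of (2.1), and (2.2),
$$
\operatorname{Var}\langle\sigma_x\rangle_{t,H}\le t\sum_y\mathbb E\big[\langle\sigma_x;\sigma_y\rangle_{t,H}^2\big]\le Ct .
$$
Together with (5.1), this gives $0\le R_L(t,H)\le C(H^{2/3}+t)$. Therefore
$$
\big[f_L(0,H)-f_L(0,0)\big]-\big[f_L(\varepsilon^2,H)-f_L(\varepsilon^2,0)\big]=\frac12\int_0^{\varepsilon^2}\big(R_L(t,H)-R_L(t,0)\big)\,dt\le C\varepsilon^2H^{2/3}.
$$
Letting $L\to\infty$, we obtain
$$
\int_0^H\big(M(0,H')-M(\varepsilon,H')\big)\,dH'\le C\varepsilon^2H^{2/3}.
$$

The integrand is nonnegative, so we may restrict the integral to $[(1-\kappa)H,H]$, where $\kappa=\varepsilon H^{-1/3}$. On this interval, $M(\varepsilon,H')\le M(\varepsilon,H)$ by FKG. Also $M(0,H')\ge(1-\kappa)M(0,H)$, because $M(0,\cdot)$ is concave by GHS. It follows that
$$
M(0,H)-M(\varepsilon,H)\le\kappa M(0,H)+\frac{C\varepsilon^2H^{2/3}}{\kappa H}\le C\varepsilon .
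$$

The two limits in the statement now follow from $M(0,H)\ge cH^{1/3}$. Finally, taking $H=A\varepsilon^3$ with $A$ a large constant gives $M(\varepsilon,H)/H\ge c\varepsilon^{-2}$ for small $\varepsilon$. ∎
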